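\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Hto}{\check{H}M}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\op}{\operatorname}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1} (#2).}

\begin{document}

\title[HF=ECH and contact invariants over the integers]{The equivalence of the Heegaard Floer and embedded contact homology contact invariants over the integers}
\author{Claude}
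\date{Autonomous unpublished manuscript}


\begin{abstract}
For every closed oriented $3$-manifold $M$ we show that the hat and plus versions of the Heegaard Floer homology of $-M$ are isomorphic over $\Z$ to the corresponding versions of the embedded contact homology of $M$, by isomorphisms which match the contact invariants up to sign. When embedded contact homology is identified with monopole Floer homology, one isomorphism does this for all contact structures on $M$. Colin, Ghiggini and Honda had proved the equivalence with $\Z/2\Z$ coefficients, for one contact structure at a time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

A contact structure on a closed three-manifold determines an element in each of three Floer homology groups. In \emph{Heegaard Floer homology} \cite{OS1} the element was defined by Ozsv\'ath and Szab\'o \cite{OSc} from a supporting open book. In \emph{monopole Floer homology} \cite{KM} it comes from the Seiberg-Witten equations on a symplectic cone \cite{KMOS}. In \emph{embedded contact homology} (ECH) \cite{Hu} it is the class of the empty set of Reeb orbits. All three elements are defined over the integers, up to sign, and reduction modulo $2$ loses information. For example, the groups can have odd torsion \cite{JM}, and the three-torus has infinitely many different integral Heegaard Floer contact invariants \cite{Ma}.

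Taubes \cite{Ta} identified ECH with monopole Floer homology over $\Z$, together with their contact invariants. Two theorems connect these groups to Heegaard Floer homology. Colin, Ghiggini and Honda \cite{CGH1,CGH2,CGH3} associate to each open book an isomorphism which matches the invariants of the contact structure that it supports. They work over $\Z/2\Z$, and they state in \cite{CGH1} that they expect the equivalence over $\Z$. Kutluhan, Lee and Taubes \cite{KLT} construct an isomorphism over $\Z$, but their theorem says nothing about contact invariants. Versions for sutured manifolds are in \cite{BS2,CGH4}.

The purpose of this paper is to match the contact invariants over $\Z$, and to do so for all contact structures at once.

\subsection{Some background}

Three-manifolds are closed, connected and oriented, and have a base point. Contact structures are positive and cooriented. \emph{Coefficients are in $\Z$ unless we say otherwise.}

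The groups $HF^+(Y)$ and $\Hto(Y)=\Hto_\bullet(Y)$ split over Spin$^c$-structures. Each summand is a relatively graded module over
$$\A(Y)=\Z[U]\otimes\Lambda^*(H_1(Y)/\op{Tors}).$$
The homologies of the mapping cones of $U$ are $\widehat{HF}(Y)$ and $\widetilde{HM}(Y)$. For a contact manifold $(M,\xi)$, the group $ECH(M,\xi)$ splits over $A\in H_1(M)$, and the homology of the cone of $U$ is $\widehat{ECH}(M,\xi)$. The empty set is a cycle which $U$ annihilates, so it defines a class in both ECH groups.

We use Taubes' theorem \cite{Ta} in the following form. Below any action bound, the ECH complex and its $U$-map are identified with a subcomplex of a monopole complex of $-M$. The empty set corresponds to a generator $\fc_\xi$, which we call the \emph{canonical cycle} and which represents the monopole contact invariant. In the limit this gives an $\A(M)$-module isomorphism and, on mapping cones (compare \cite[Section 1.2]{CGH1}), a group isomorphism
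\begin{equation}\label{eq:taubes}
\begin{split}
ECH(M,\xi,A)&\simeq \Hto(-M,\fs_\xi+PD(A)),\\
\widehat{ECH}(M,\xi,A)&\simeq \widetilde{HM}(-M,\fs_\xi+PD(A)).
\end{split}
\end{equation}
Both preserve relative gradings and contact invariants.

\subsection{Main results}

Our first theorem is the integral version of the main theorems of \cite{CGH1,CGH2} and of \cite{CGH3}. We treat both versions, since the hat and plus contact invariants are not equivalent \cite{CM}.

\begin{thm}\label{thm:ech}
Let $(M,\xi)$ be a contact three-manifold. For each $A\in H_1(M;\Z)$ there are isomorphisms of relatively graded groups
\begin{align*}
\widehat\Phi&:\widehat{HF}(-M,\fs_\xi+PD(A);\Z)\stackrel\sim\longrightarrow\widehat{ECH}(M,\xi,A;\Z),\\
\Phi^+&:HF^+(-M,\fs_\xi+PD(A);\Z)\stackrel\sim\longrightarrow ECH(M,\xi,A;\Z),
\end{align*}
the second of which is $\A(M)$-linear. For $A=0$ they take the Heegaard Floer contact invariant of $\xi$ to the ECH contact invariant of $\xi$, up to sign.
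\end{thm}

The ECH groups of different contact structures on $M$ can be compared through \eqref{eq:taubes}. Theorem~\ref{thm:ech} follows from \eqref{eq:taubes} and the next theorem, in which the isomorphisms do not depend on $\xi$.

\begin{thm}\label{thm:main}
For every three-manifold $M$ and every Spin$^c$-structure $\fs$ there are isomorphisms of relatively graded groups
\begin{align*}
\widehat\Phi&:\widehat{HF}(-M,\fs;\Z)\stackrel\sim\longrightarrow\widetilde{HM}(-M,\fs;\Z),\\
\Phi^+&:HF^+(-M,\fs;\Z)\stackrel\sim\longrightarrow \Hto(-M,\fs;\Z),
\end{align*}
the second of which is $\A(M)$-linear, with the following property. For {\em every} contact structure $\xi$ on $M$ with $\fs_\xi=\fs$, they take the Heegaard Floer contact invariant of $\xi$ to its monopole contact invariant, up to sign.
\end{thm}

\begin{cor}\label{cor:main}
The following hold for both the hat and the plus versions.
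\begin{enumerate}
\item The signs of the contact invariants of all contact structures on $M$ can be chosen so that the Heegaard Floer and the monopole invariants satisfy the same linear relations over $\Z$. Each contact invariant has the same order and the same divisibility in the three theories.
\item For any commutative coefficient ring $R$ there are isomorphisms of relatively graded $R$-modules which match the contact invariants as in Theorems~\ref{thm:ech} and \ref{thm:main}.
\end{enumerate}
\end{cor}

These are existence statements. We do not show that our isomorphisms are canonical, that they commute with all cobordism maps, or that they reduce modulo $2$ to the maps of \cite{CGH1,CGH3}. In particular we do not settle the naturality conjecture of \cite[Section 1.2]{CGH1}. We also do not treat twisted coefficients.

\subsection{Outline of proof}

We apply the theorem of Kutluhan, Lee and Taubes to an auxiliary manifold with large first Betti number. The manifold is chosen so that the Floer homology of $-M$, with finitely many contact invariants marked in it, can be read off from the action of $H_1$. Any module isomorphism for the auxiliary manifold then induces an isomorphism of the required kind. We never look inside their construction.

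The first step concerns subgroups. Let $K\subset Y$ be a null-homologous knot. A large negative surgery on $K$ leaves the Floer homology unchanged in suitable Spin$^c$-structures. We follow it by zero surgeries on many Whitehead doubles of the meridian of $K$. The Floer homology of $Y$ is the quotient of the new Floer homology by the kernels of the new homology classes. The kernel of the product of these classes maps onto a subgroup of that quotient. When $K$ is the binding of an open book, the subgroup can be arranged to be the one generated by the contact invariant.

A cyclic subgroup determines its generator up to sign if it is infinite, but not in general. The second step removes this difficulty. We show that every contact manifold becomes Stein fillable after one Legendrian surgery on a Whitehead double. The map of this surgery is split surjective, and it sends a primitive element to the given contact invariant. Its kernel is again a subgroup to which the first step applies.

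This proves the plus version for finitely many contact structures. A finiteness argument gives it for all of them, and the hat version follows by a connected sum with a fibered manifold.

Several ingredients are familiar. The relation between the contact invariant and surgery on the binding goes back to \cite{OSc}; see also \cite{HP}. Lemma~\ref{lem:sphere} is a Floer version of a relation for embedded spheres \cite{FS}, and Lemma~\ref{lem:meridian} is a Floer version of the formula for surgery along a circle \cite{OSh}. Undoing a clasp by a blow-up and cancelling a negative Dehn twist by the chain relation are standard devices. The last step of Section~\ref{sec:lift} is a variant of Honda's folding \cite{Ho}.

\subsection{Organization of the paper}

Section~\ref{sec:review} states the known results that we use. Section~\ref{sec:surgery} derives some facts about surgery in both theories. In Section~\ref{sec:subgroups} we construct the auxiliary manifold and prove the comparison theorem for subgroups. In Section~\ref{sec:lift} we construct the Legendrian surgery. The plus version of Theorem~\ref{thm:main} is proved in Section~\ref{sec:plus}, and the hat version and Corollary~\ref{cor:main} in Section~\ref{sec:hat}.

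\section{Review of the two Floer theories}\label{sec:review}

\emph{Until Section~\ref{sec:hat}, the letter $F$ stands for either $F^H=HF^+$ or $F^{SW}=\Hto$, and a statement about $F$ is asserted for both.} We add the superscripts $H$ and $SW$ to other symbols when the theories have to be distinguished.

\subsection{The groups}

If $c_1(\fs)$ is not torsion, then $F(Y,\fs)$ is a finitely generated abelian group. If $c_1(\fs)$ is torsion, then $F(Y,\fs)$ is nonzero, relatively $\Z$-graded, bounded below and finitely generated in each degree, and $U$ is bijective in high degrees. In both cases every element is annihilated by a power of $U$, and $\ker U$ is finitely generated.

\begin{thm}[Kutluhan-Lee-Taubes]\label{thm:klt}
For every $(Y,\fs)$, the relatively graded $\A(Y)$-modules $F^H(Y,\fs)$ and $F^{SW}(Y,\fs)$ are isomorphic.
\end{thm}

This is \cite[Part V, Theorem 1.4]{KLT}, combined with \cite[Theorem 31.1.1]{KM} to remove the balanced perturbation. We often use it through the following lemma. A map is \emph{homogeneous} if it preserves relative gradings.

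\begin{lemma}[Isomorphism criterion]\label{lem:hopf}
Let $B$ and $B'$ be groups of the form $F(Y,\fs)$, from either theory, which are isomorphic as relatively graded $\Z[U]$-modules. Let $f:B\to B'$ be homogeneous and $U$-linear. If $f$ is injective and $f\otimes\F_p$ is injective for every prime $p$, then $f$ is an isomorphism. In particular, $f$ is an isomorphism if it has a homogeneous $U$-linear left or right inverse.
\end{lemma}

\begin{proof}
We may assume $B'=B$. In the torsion case, $f$ maps $\ker U$ injectively to itself. Since $\ker U$ is nonzero and occupies finitely many degrees, $f$ has degree zero. Hence in both cases $f$ is a direct sum of endomorphisms of finitely generated abelian groups. Each of them is surjective modulo every prime, and is therefore surjective. If $f$ has a right inverse, apply this argument to the right inverse.
\end{proof}

\subsection{Cobordism maps}

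A Spin$^c$-cobordism $(W,\ft)$ from $Y_0$ to $Y_1$ induces a map $F_{W,\ft}:F(Y_0,\ft|_{Y_0})\to F(Y_1,\ft|_{Y_1})$, defined up to sign, with the following properties.
\begin{enumerate}
\item[(C1)] It is homogeneous and $U$-linear. If $\eta_i\in H_1(Y_i)$, $i=0,1$, are homologous in $W$, then $F_{W,\ft}\circ\eta_0=\pm\eta_1\circ F_{W,\ft}$.
\item[(C2)] If $W=W_1\cup_Y W_2$ and $H_2(Y)\to H_2(W,\partial W)$ is zero, then $\ft$ is determined by its restrictions $\ft_1,\ft_2$, and $F_{W,\ft}=\pm F_{W_2,\ft_2}\circ F_{W_1,\ft_1}$.
\item[(C3)] A product induces $\pm id$. Passing from $W$ to $W\#\CPb$ changes the map at most by a sign, provided $c_1$ takes the value $\pm1$ on the exceptional sphere.
\end{enumerate}
For $F^{SW}$ see \cite[Sections 23--26 and 39.3]{KM}. For $F^H$ see \cite{OS4}. The identifications between the groups of different Heegaard diagrams, on which \cite{OS4} relies, are canonical up to sign by \cite{Ga}; see also \cite{JTZ,AM}. All our handles and isotopies avoid the base point.

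\begin{convention}\label{conv}
A null-homologous knot $K$ always comes with the class in $H_2(Y,K)$ of an oriented Seifert surface $\Sigma$. When a $2$-handle is attached along $K$, we write $\widehat\Sigma$ for the capped-off surface. An extension of $\fs$ over the handle is determined by $\langle c_1,\widehat\Sigma\rangle$. We omit Spin$^c$-structures from the notation when they are determined in this way.

If several such knots have pairwise linking numbers zero, each Seifert class can be represented in the complement of the other knots. A handle map for one knot is then also defined after surgery on the others, and we use the same symbol for it. Maps belonging to different knots commute up to sign by (C2), because the two compositions come from the same Spin$^c$-cobordism. The same applies to the dual handles and to the cobordisms of Lemma~\ref{lem:section}.

Whenever we use (C2), the second homology of the middle manifold is generated by classes which bound in $W$ or can be moved into an end of $W$. The one exception is checked in the proof of Lemma~\ref{lem:meridian}.
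\end{convention}

\subsection{Contact invariants}

We write $c(\xi)\in F(-M,\fs_\xi)$ for the contact invariant. It is homogeneous and lies in $\ker U$. For the standard $S^3$ it generates $\ker U\simeq\Z$, which is a direct summand of the group $F(S^3)$.

\begin{thm}[Legendrian surgery]\label{thm:stein}
Let $(M',\xi')$ be obtained from $(M,\xi)$ by Legendrian surgery on a knot. View the Stein cobordism $W$ as a cobordism from $-M'$ to $-M$, and let $\fk$ be its canonical Spin$^c$-structure. Then $F_{W,\fk}(c(\xi'))=\pm c(\xi)$, and $F_{W,\ft}(c(\xi'))=0$ for $\ft\neq\fk$.
\end{thm}

For $F^H$ this is \cite[Theorem 4.2]{OSc}, in the refined form of \cite{Pl} and \cite[Lemma 2.11]{Gh}. For $F^{SW}$ it comes from the following result of Hutchings and Taubes \cite[Sections 5--7]{HT}, which does not involve a choice of coefficients.
\begin{enumerate}
\item[($\ast$)] On an exact symplectic cobordism with a large Taubes perturbation, an instanton of index $0$ or $1$ which tends to the canonical cycle at the convex end also tends to the canonical cycle at the concave end. There is exactly one such instanton of index $0$. It is nondegenerate and belongs to $\fk$.
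\end{enumerate}
The consequences of ($\ast$) are stated modulo $2$ in \cite{HT}; their validity over $\Z$ is recorded in \cite[Remark 2.24]{BS1}. Both theories are symmetric under conjugation of Spin$^c$-structures, and we label Spin$^c$-structures in each so that Theorem~\ref{thm:stein} holds as stated.

Call an element of an abelian group \emph{primitive} if some homomorphism to $\Z$ takes the value $1$ on it. Theorem~\ref{thm:stein} gives:

\begin{cor}\label{cor:primitive}
If $(M,\xi)$ is obtained from the standard $S^3$ by Legendrian surgeries, then $c(\xi)$ is primitive.
\end{cor}

\subsection{Surgery on a null-homologous knot}

Let $K\subset Y$ be null-homologous and let $n\geq1$. Let $W_n(K)$ be the cobordism from $Y$ to $Y_{-n}(K)$ given by a $(-n)$-framed $2$-handle. For $k\in\Z$, let $\ft_k$ be the extension of $\fs$ with $\langle c_1(\ft_k),\widehat\Sigma\rangle=n-2k$, and let $\fs_k$ be its restriction to $Y_{-n}(K)$. We write
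$$\pi^n_k=\pi^n_k(K):F(Y,\fs)\to F(Y_{-n}(K),\fs_k)$$
for the induced map. Adding a $(-1)$-framed handle along a meridian turns $W_n(K)$ into $W_{n-1}(K)\#\CPb$. By (C2) and (C3), both $\pi^{n-1}_k$ and $\pi^{n-1}_{k-1}$ are compositions of $\pi^n_k$ with a cobordism map. Hence
\begin{equation}\label{eq:factor}
\pi^d_l\ \text{ factors through }\ \pi^n_k\quad\text{if } 1\leq d\leq n \text{ and } k-(n-d)\leq l\leq k.
\end{equation}

On the Heegaard Floer side these maps are computed by the knot complex $C=CFK^\infty(Y,K,\fs)$, for the appropriate orientation of $K$. Let $\mathcal F(K,a)=C\{i=0,\,j\leq a\}$ be the knot filtration of $\widehat{CF}(Y,\fs)$.

\begin{thm}[Ozsv\'ath-Szab\'o]\label{thm:large}
Suppose $\Sigma$ has genus $g$, and fix $k\geq0$.
\begin{enumerate}
\item If $n\geq\max(2g-1,2k,1)$, then $HF^+(Y_{-n}(K),\fs_k)$ is isomorphic to $H_*(C\{i\geq0,\,j\geq-k\})$ as a relatively graded $\Z[U]$-module. For all large $n$ the isomorphism identifies $\pi^n_k$ with the projection from $C\{i\geq0\}$.
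\item $\mathcal F(K,a)$ is acyclic for $a<-g$. If $\Sigma$ is a page of an open book, then the sum over all $\fs$ of the groups $H_*(\mathcal F(K,-g))$ is $\Z$.
\item The filtration of a connected sum is the tensor product filtration.
\end{enumerate}
\end{thm}

See \cite[Theorem 4.1, Remark 4.3, Theorems 5.1 and 7.1]{OSk}, \cite{Ra} and \cite[Theorem 1.1]{OSc}. Filter the subcomplex $C\{i\geq0,\,j<-k\}$ by $i$. By (2) it is acyclic if $k\geq g$, and it is quasi-isomorphic to $\mathcal F(K,-g)$ if $k=g-1$. So in Heegaard Floer homology, for all large $n$, the map $\pi^n_k$ is an isomorphism if $k\geq g$, and for $g\geq 1$
\begin{equation}\label{eq:top}
\ker\pi^n_{g-1}(K)=\op{Im}\big(H_*(\mathcal F(K,-g))\to HF^+(Y,\fs)\big).
\end{equation}

On the monopole side we use only the basic exact triangle.

\begin{thm}[Exact triangle]\label{thm:triangle}
For every $n\in\Z$ there is an exact sequence
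$$\cdots\to\Hto(Y)\to\Hto(Y_n(K))\to\Hto(Y_{n+1}(K))\to\Hto(Y)\to\cdots$$
in which each map is a signed sum of the maps $F_{W,\ft}$ of the $2$-handle cobordism.
\end{thm}

This is due to \cite{KMOS} modulo $2$ and to Qiu and Ye \cite[Theorem 1.2]{QY} over $\Z$. It is proved at the chain level, so it also holds with coefficients in $\F_p$.

\section{Some surgery maps}\label{sec:surgery}

In this section we prove the facts about large surgeries, zero surgeries and Whitehead doubles which are needed in both theories.

\subsection{Large negative surgeries}

\begin{prop}\label{prop:far}
Given $(Y,\fs)$ and a null-homologous knot $K$, there is $k_0$ such that, for each $k\geq k_0$, the map $\pi^n_k(K)$ is an isomorphism for all large $n$.
\end{prop}

\begin{proof}
We have seen this for $F^H$. Consider $F^{SW}$, with coefficients in $\Z$ or in any $\F_p$. Take a Seifert surface of genus $g\geq1$ and fix $d\geq2g$.

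We claim that the map $\Hto(Y_{-d+1}(K))\to\Hto(Y)$ of Theorem~\ref{thm:triangle} is zero. After $d-1$ blow-ups its cobordism contains $Y_0(K)$ as a separating hypersurface. Any Spin$^c$-structure extends over the blow-ups, with $c_1=\pm1$ on each exceptional sphere, in such a way that $|\langle c_1,\widehat\Sigma\rangle|\geq d-1>2g-2$ for $\widehat\Sigma\subset Y_0(K)$. For a suitable metric there are no solutions on $Y_0(K)$ in such a Spin$^c$-structure \cite[Section 40.1]{KM}. Stretching the neck and using (C3) proves the claim. It follows that a signed sum $\sum_l\pm\pi^d_l$ is injective.

Fix chain maps inducing the $\pi^d_l$. Each generator of the complex of $(Y,\fs)$ is annihilated by all but finitely many of them \cite[Section 25.3]{KM}. There is a finite set of generators whose span represents $\ker U$ for all our coefficient rings, because in the torsion case $U$ is bijective in high degrees over $\Z$, hence over every $\F_p$. So there is $k_0\geq g$, independent of the coefficients, such that $\pi^d_l$ vanishes on $\ker U$ for $|l|>k_0$.

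Let $k\geq k_0$ and $n\geq d+k+k_0$. By \eqref{eq:factor}, an element of $\ker U\cap\ker\pi^n_k$ is annihilated by all the $\pi^d_l$, and is therefore zero. Since every element is annihilated by a power of $U$, the map $\pi^n_k$ is injective. The group $\Hto(Y,\fs)\otimes\F_p$ embeds naturally in $\Hto(Y,\fs;\F_p)$, so the integral map remains injective after tensoring with $\F_p$. For large $n$ its source and target are isomorphic, by Theorems~\ref{thm:klt} and \ref{thm:large}. Lemma~\ref{lem:hopf} completes the proof.
\end{proof}

\begin{lemma}\label{lem:sphere}
If $K$ is an unknot, with a disk as its Seifert surface, then $\pi^d_0=\pm\pi^d_d$ for every $d\geq1$.
\end{lemma}

\begin{proof}
Attach $(-1)$-framed handles along $d-1$ meridians. We obtain $Y\times[0,1]$ blown up $d$ times, and $\widehat\Sigma$ is the sum of the exceptional spheres. Consider the extensions of $\fs$ for which $c_1$ is $+1$ on all of these spheres, or $-1$ on all of them. They restrict to $\ft_0$ and $\ft_d$. They differ by $PD[\widehat\Sigma]$, so they agree on the cobordism formed by the new handles. If $f$ is the map of that cobordism, then $f\circ\pi^d_0=\pm id$ and $f\circ\pi^d_d=\pm id$. By Theorems~\ref{thm:klt} and \ref{thm:large} and Lemma~\ref{lem:hopf}, $f$ is an isomorphism.
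\end{proof}

\subsection{Zero surgery and the action of the meridian}

Let $J\subset Y$ be null-homologous. On $Y_0(J)$ we always use the Spin$^c$-structure with $\langle c_1,\widehat\Sigma\rangle=0$. Let $\gamma\in H_1(Y_0(J))$ be the class of the meridian of $J$. We write
$$e:F(Y)\to F(Y_0(J)),\qquad q:F(Y_0(J))\to F(Y)$$
for the maps of the $0$-framed handles along $J$ and along its meridian.

When $J$ is an unknot we write $\theta$ for $e$ and $\delta$ for $\gamma$. The map $\theta$ has a left inverse $t$, given by a $3$-handle. Let $\sigma:F(Y)\to F(Y\#(S^1\times S^2))$ be the map of a $1$-handle. In Heegaard Floer homology \cite{OS1,OS4} we have
$$HF^+(Y\#(S^1\times S^2))=HF^+(Y)\otimes\langle\theta_+,\theta_-\rangle,$$
the class $\delta$ acts by $\theta_+\mapsto\theta_-\mapsto0$, and $\sigma(x)=x\otimes\theta_+$, $\theta(x)=x\otimes\theta_-$, all up to sign.

\begin{lemma}\label{lem:meridian}
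There are automorphisms $\phi$ of all the groups $F(Y,\fs)$, commuting with cobordism maps up to sign, such that $\gamma=\pm\phi\circ e\circ q$ on $F(Y_0(J))$ for every null-homologous knot $J$.
\end{lemma}

\begin{proof}
Put $\phi=t\circ\delta\circ\sigma$. The three factors are supported in a ball, so $\phi$ commutes with cobordism maps up to sign. We claim that $\phi$ is invertible and $\delta\circ\sigma=\pm\theta\circ\phi$.

For $F^H$ this is clear, with $\phi=\pm id$. For $F^{SW}$, apply Theorem~\ref{thm:triangle} to the unknot with $n=0$. The map which follows $\theta$ comes from a handle that cancels the $1$-handle. It is therefore a left inverse of $\pm\sigma$, and it annihilates $\op{Im}\delta$ by (C1). Hence the middle group is $\op{Im}\sigma\oplus\op{Im}\theta$, and $\op{Im}\delta\subset\op{Im}\theta$. Also $\op{Im}\theta\subset\ker\delta$ by (C1). By Theorem~\ref{thm:klt}, $\ker\delta=\op{Im}\delta$. Thus $\delta\circ\sigma$ is an isomorphism onto $\op{Im}\theta$, which proves the claim.

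Write $Y'=Y_0(J)$. The cobordism of $e\circ q$ is obtained from $Y'\times[0,1]$ by attaching a handle along $\gamma$ and then a handle along a $0$-framed meridian of $\gamma$. Attach them in the other order. The middle manifold is now $Y'\#(S^1\times S^2)$. Its sphere is homologous to the difference of the copies of $\widehat\Sigma$ in the two ends, so (C2) applies. We obtain $e\circ q=\pm\rho\circ\theta$, where $\rho$ is the map of a handle along a knot which meets the sphere once and has class $\gamma\pm\delta$. Then $\rho\circ\sigma=\pm id$ by handle cancellation, and $\rho\circ(\gamma\pm\delta)=0$ by (C1). Therefore
$$e\circ q\circ\phi=\pm\rho\circ\delta\circ\sigma=\pm\rho\circ\gamma\circ\sigma=\pm\gamma.$$
\end{proof}

\subsection{Negative doubles}

\begin{defn}
A knot $J\subset Y$ is a \emph{negative double} in the solid torus $V\subset Y$ if it is a Whitehead double of the core of $V$, with any twisting and with a negative clasp. Equivalently, in $-Y$ it bounds the genus one surface obtained by plumbing a positive Hopf band onto an annulus along the core. We always use this Seifert surface.
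\end{defn}

For example, the left-handed trefoil is a negative double. Let $v:F(Y_{1}(J))\to F(Y)$ be the map of the $2$-handle which undoes $(+1)$-surgery, in either of the two Spin$^c$-structures with $\langle c_1,\widehat\Sigma\rangle=\pm1$.

\begin{lemma}\label{lem:section}
Let $J$ be a negative double in $V$. Then $q$ and $v$ have right inverses $s$ which are maps of cobordisms supported in $V$.
\end{lemma}

\begin{proof}
Turned upside down, the cobordism of $q$ (resp.\ $v$) is a handle attached to $-Y$ along $J$ with framing $0$ (resp.\ $-1$). Let $O\subset V$ be a small circle around the Hopf band. It has linking number zero with $J$, and $(-1)$-surgery on $O\subset -Y$ untwists the band and makes $J$ bound a disk in $V$. Attach a $(-1)$-framed handle along $O$, and in the case of $q$ also a $3$-handle cancelling the handle along $J$. Attaching the handle along $O$ first, we see that the total cobordism is a product blown up once (resp.\ twice). Now turn it back and apply (C2) and (C3).
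\end{proof}

Suppose $J_\alpha$, $\alpha\in I$, are negative doubles in disjoint solid tori. For $T\subset I$ we write $q_T$, $v_T$, $e_T$, $s_T$ for the composition, in any order, of the maps with indices in $T$.

\begin{lemma}\label{lem:sum}
$\ker q_T=\sum_{\alpha\in T}\ker q_\alpha$ and $\ker v_T=\sum_{\alpha\in T}\ker v_\alpha$.
\end{lemma}

\begin{proof}
The inclusions $\supset$ hold because the maps commute up to sign. Conversely, every $x$ is congruent to $s_\alpha q_\alpha x$ modulo $\ker q_\alpha$. Doing this for each $\alpha\in T$ in turn, $x$ is congruent to $\pm s_Tq_Tx$ modulo $\sum_\alpha\ker q_\alpha$. The proof for $v$ is the same.
\end{proof}

\section{Subgroups detected by the homology action}\label{sec:subgroups}

In this section we associate to a null-homologous knot $K$ subgroups $N_j(K)\subset\ker\pi^d_j(K)$. We then show that a subgroup lying between the two can be recovered from the module structure of an auxiliary manifold.

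\subsection{Definition of $N_j(K)$}

Let $J_1,\dots,J_m$ be untwisted negative doubles of $m$ meridians of $K$, in disjoint solid tori. Near each $J_\alpha$, the link $K\cup J_\alpha$ is a Whitehead link summed onto $K$. An isotopy exchanges the two components of the Whitehead link. So we can also draw $J_\alpha$ as a round circle, and $K$ as passing through it twice with a negative clasp.

The $J_\alpha$ form an unlink in $Y$. After zero surgery on them, $K$ becomes
$$K^{(m)}=K\#\,m\,\mathsf W\ \subset\ Y\#\,m(S^1\times S^2).$$
Here $\mathsf W$ is the mirror of the binding of the open book whose page is a once-punctured torus and whose monodromy is one positive nonseparating Dehn twist. That open book supports the tight contact structure on $S^1\times S^2$. The hyperelliptic involution shows that $\mathsf W$ is invertible.

Attaching handles along $K$ with framing $-n$ and along the $J_\alpha$ with framing $0$, in either order, gives the map
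\begin{equation}\label{eq:Pi}
\Pi^n_{k,m}(K)=e_m\circ\dots\circ e_1\circ\pi^n_k(K)=\pm\,\pi^n_k(K^{(m)})\circ\theta^m.
\end{equation}

\begin{defn}
For $j\geq0$ let
$$N_j(K)=\bigcap_{m\geq0,\ n\geq1}\ker\Pi^n_{j+m,m}(K)\ \subset\ F(Y,\fs).$$
\end{defn}

By \eqref{eq:factor}, for each $m$ it is enough to consider large $n$.

\begin{lemma}\label{lem:upper}
If $n>4m$, then $\ker\Pi^n_{k,m}(K)\subset\ker\pi^{n-4m}_{k-m}(K)$.
\end{lemma}

\begin{proof}
Use the picture in which $K$ has $m$ negative clasps. Around one crossing of each clasp, place a small circle which has linking number $2$ with $K$ and is unlinked from the $J_\alpha$. Extend the cobordism of $\Pi^n_{k,m}(K)$ by $(-1)$-framed handles along these circles.

If we attach the new handles first, they blow up $Y\times[0,1]$ at $m$ points and undo the clasps. The framing of $K$ becomes $-n+4m$, and the $J_\alpha$ become split $0$-framed unknots. Let $\widehat\Sigma'$ be the capped-off surface for the new handle along $K$, and let $E_\alpha$ be the exceptional spheres, oriented so that $\widehat\Sigma=\widehat\Sigma'+2\sum E_\alpha$. Take the Spin$^c$-structure with
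$$\langle c_1,E_\alpha\rangle=1,\qquad\langle c_1,\widehat\Sigma'\rangle=(n-4m)-2(k-m).$$
Then $\langle c_1,\widehat\Sigma\rangle=n-2k$. Hence $\theta^m\circ\pi^{n-4m}_{k-m}(K)$ factors through $\Pi^n_{k,m}(K)$, and $\theta^m$ is injective.
\end{proof}

\subsection{Elements of $N_j(K)$}

The next lemma is needed only in Heegaard Floer homology.

\begin{lemma}[Genus one knots]\label{lem:genusone}
Suppose $K$ has a genus one Seifert surface and $\pi^1_0(K)$ has a right inverse which is a cobordism map. Then $\ker\pi^1_0(K)\subset N^H_0(K)$ in $HF^+(Y,\fs)$.
\end{lemma}

\begin{proof}
By \eqref{eq:factor}, $\pi^1_0=f\circ\pi^n_0$ for a cobordism map $f$, which therefore has a right inverse. Its source and target are isomorphic by Theorem~\ref{thm:large}(1), so $f$ is an isomorphism by Lemma~\ref{lem:hopf}. By \eqref{eq:top}, every $x\in\ker\pi^1_0$ is then represented by a cycle in $\mathcal F(K,-1)$.

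The class $\theta_-\in\widehat{HF}(S^1\times S^2)$ is the contact invariant of the tight contact structure. By the definition of the invariant \cite{OSc}, it is represented in $\mathcal F(\mathsf W,-1)$. By Theorem~\ref{thm:large}(3), $\theta^m(x)$ is represented in $\mathcal F(K^{(m)},-1-m)$. The Seifert surface of $K^{(m)}$ has genus $1+m$, so \eqref{eq:top} gives $\pi^n_m(K^{(m)})(\theta^m x)=0$ for large $n$.
\end{proof}

\begin{lemma}[Bindings]\label{lem:binding}
Let $K$ be the connected binding of an open book supporting $(M,\xi)$. Take as its Seifert surface a page $\Sigma$, of genus $g\geq1$. Then in both theories
$$c(\xi)\in N_{g-1}(K)\subset F(-M,\fs_\xi).$$
\end{lemma}

\begin{proof}
Turned upside down, the cobordism of $\theta$ is a Legendrian surgery on a core circle of the tight $S^1\times S^2$. By Theorem~\ref{thm:stein}, $\theta^m(c(\xi))$ is, up to sign, the contact invariant of the open book with binding $K^{(m)}$, whose genus is $g+m$. By \eqref{eq:Pi} it is therefore enough to prove that $\pi^n_{g-1}(K)(c(\xi))=0$ for every open book as in the statement and every $n\geq1$.

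Let $L$ be a Legendrian approximation of $K$ with $tb(L)=1-p$, where $p\geq1$. Since $tb(L)-rot(L)=2g-1$, we have $rot(L)=2-2g-p$. Put $Y=-M$. Legendrian surgery on $L$ gives a contact structure $\xi'$ and a cobordism $W'$ from $Y_p(K)$ to $Y$. Its capped-off surface $\widehat\Sigma'$ has square $-p$, and $\langle c_1(\fk),\widehat\Sigma'\rangle=rot(L)$ \cite{Go}.

Let $W=W'\cup W_n(K)$, with the Spin$^c$-structure $\ft$ that restricts to $\fk$ and $\ft_{g-1}$. By Theorem~\ref{thm:stein},
$$F_{W,\ft}(c(\xi'))=\pm\pi^n_{g-1}(c(\xi)).$$
The second handle of $W$ is attached along a meridian of the attaching circle of the first, which is an unknot in $Y_p(K)$. It gives a sphere $Q$ in the class $\widehat\Sigma-\widehat\Sigma'$, with
$$Q\cdot Q=-(n+p),\qquad\langle c_1(\ft),Q\rangle=(n-2g+2)-(2-2g-p)=n+p.$$
Attach this handle first and apply Lemma~\ref{lem:sphere} with $d=n+p$. We get $F_{W,\ft}=\pm F_{W,\ft+PD[Q]}$. Since $Q\cdot\widehat\Sigma'=p\neq0$, the restriction of $\ft+PD[Q]$ to $W'$ is not $\fk$. By Theorem~\ref{thm:stein}, $F_{W,\ft+PD[Q]}(c(\xi'))=0$.
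\end{proof}

\subsection{The comparison theorem}

An isomorphism $F^H(Y,\fs)\to F^{SW}(Y,\fs)$ is \emph{admissible} if it is homogeneous, commutes with $U$, and commutes or anticommutes with each element of $H_1(Y)$.

\begin{thm}\label{thm:compare}
Let $K_1,\dots,K_r$ be null-homologous knots in $Y$, and let $j_1,\dots,j_r\geq0$ and $d\geq1$ be integers. For each $\fs$ there is an admissible isomorphism $\Psi:F^H(Y,\fs)\to F^{SW}(Y,\fs)$ such that, for all $i$,
$$\Psi\big(N^H_{j_i}(K_i)\big)\subset\ker\pi^d_{j_i}(K_i),\qquad\Psi^{-1}\big(N^{SW}_{j_i}(K_i)\big)\subset\ker\pi^d_{j_i}(K_i).$$
\end{thm}

\begin{proof}
The subgroups in the statement depend only on the isotopy class of each knot separately. By passing the knots through one another, we may assume that they are disjoint and have pairwise linking numbers zero.

\step{1}{The large surgeries} For integers $m_i\geq1$ and $n_i\geq d+4m_i$, put $k_i=j_i+m_i$ and
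$$P_i=\pi^{n_i}_{k_i}(K_i),\qquad P_i'=\pi^{n_i-4}_{k_i-1}(K_i),\qquad R_i=\pi^d_{j_i}(K_i).$$
We choose the pairs $(m_i,n_i)$ in the order $i=1,\dots,r$. At stage $i$, consider the finitely many Spin$^c$-manifolds reached from $(Y,\fs)$ by one of $P_l,P_l',R_l$ for each $l<i$, and by either $R_l$ or no surgery for each $l>i$. By Proposition~\ref{prop:far} we can take $m_i$, and then $n_i$, so large that $P_i$ and $P_i'$ are isomorphisms on all of these, in both theories.

Let $P=P_r\circ\dots\circ P_1$. Since maps with different indices commute up to sign, we have:
\begin{enumerate}
\item[(a)] $P$ is an isomorphism;
\item[(b)] if $P_i$ is replaced by $P'_i$, the composition is still an isomorphism;
\item[(c)] if $P_i$ is replaced by $R_i$, the kernel of the composition is $\ker R_i$.
\end{enumerate}
Let $Y^\flat$ be the result of the $(-n_i)$-surgeries, and let $B=F(Y^\flat)$ be the target of $P$.

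\step{2}{The Whitehead doubles} For each $i$, take untwisted negative doubles $J_\alpha$, $\alpha\in I_i$, of $m_i$ meridians of $K_i$. Let $I=I_1\sqcup\dots\sqcup I_r$. The $J_\alpha$ are negative doubles in disjoint solid tori in $Y^\flat$.

For $\alpha\in I_i$, apply Lemma~\ref{lem:upper} with $m=1$ to $K_i$, after the surgeries on the other $K_l$. Together with (b), it shows that $e_\alpha\circ P$ is injective. Hence
\begin{equation}\label{eq:inj}
e_\alpha|_B\ \text{ is injective for every }\alpha\in I.
\end{equation}
Next let $D_i=\ker(e_{I_i}|_B)$. Up to sign, $e_{I_i}\circ P$ is the composition of $\Pi^{n_i}_{k_i,m_i}(K_i)$ with the $P_l$, $l\neq i$, in either order. Using one order and the definition of $N_{j_i}$, and then the other order with Lemma~\ref{lem:upper}, \eqref{eq:factor} and (c), we obtain
\begin{equation}\label{eq:sandwich}
N_{j_i}(K_i)\subset P^{-1}(D_i)\subset\ker R_i.
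\end{equation}

\step{3}{The auxiliary manifold} Let $Y'$ be obtained from $Y^\flat$ by zero surgery on all the $J_\alpha$. Let $X=F(Y')$, and let $\gamma_\alpha$ be the meridians, acting on $X$. By Lemma~\ref{lem:section}, $q_I:X\to B$ is surjective. For $T\subset I$ write $\gamma_T=\prod_{\alpha\in T}\gamma_\alpha$. By Lemma~\ref{lem:meridian}, $\ker\gamma_T=\ker(e_T\circ q_T)$. We claim that
\begin{equation}\label{eq:def1}
q_I(\ker\gamma_T)=\ker(e_T|_B).
\end{equation}
If $e_Tq_Tx=0$, then applying $q_{I-T}$ gives $e_Tq_Ix=0$. Conversely, let $y\in B$ satisfy $e_Ty=0$, and put $x=s_Iy$. Then $q_Ix=\pm y$ and $e_Tq_Tx=\pm s_{I-T}e_Ty=0$. This proves \eqref{eq:def1}.

By \eqref{eq:inj} and \eqref{eq:def1} we have $\ker q_\alpha\subset\ker\gamma_\alpha\subset\ker q_I$. With Lemma~\ref{lem:sum} this gives
$$\ker q_I=\sum_{\alpha\in I}\ker\gamma_\alpha.$$
Thus $q_I$ identifies $B$ with $X/\sum_\alpha\ker\gamma_\alpha$, and it identifies $D_i$ with the image of $\ker\gamma_{I_i}$. These descriptions involve only the $\A(Y')$-module $X$, and they hold in both theories.

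\step{4}{Conclusion} Apply Theorem~\ref{thm:klt} to $Y'$. By Step 3, the isomorphism $X^H\to X^{SW}$ descends to an isomorphism $\Psi^\flat:B^H\to B^{SW}$ with $\Psi^\flat(D_i^H)=D_i^{SW}$. Let
$$\Psi=(P^{SW})^{-1}\circ\Psi^\flat\circ P^H.$$
It is admissible by (C1), since every class in $H_1(Y)$ is represented by a loop which avoids the surgeries. The two inclusions follow from \eqref{eq:sandwich}.
\end{proof}

\section{Legendrian surgery to a Stein fillable contact structure}\label{sec:lift}

In this section we construct the surgery which lifts a contact invariant to a primitive element.

\subsection{Statement}

\begin{prop}\label{prop:lift}
Every contact three-manifold $(M,\xi)$ contains a Legendrian knot $L$ with the following properties.
\begin{enumerate}
\item As a knot in $-M$, $L$ is a negative double. With respect to its genus one surface, $tb(L)=0$ and $rot(L)=\pm1$.
\item The result $(\widetilde M,\widetilde\xi)$ of Legendrian surgery on $L$ can be obtained from the standard $S^3$ by Legendrian surgeries.
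\end{enumerate}
\end{prop}

Put $Y=-M$. By (1), $-\widetilde M=Y_1(L)$, and the map of Theorem~\ref{thm:stein} is one of the maps $v$ of Lemma~\ref{lem:section}. The core $L^*\subset Y_1(L)$ of the surgery bounds the same genus one surface as $L$. With a suitable orientation of this surface,
\begin{equation}\label{eq:v}
v=\pi^1_0(L^*),\qquad v(c(\widetilde\xi))=\pm c(\xi).
\end{equation}
By (2) and Corollary~\ref{cor:primitive}, $c(\widetilde\xi)$ is primitive.

\subsection{Proof of Proposition~\ref{prop:lift}}

We write $\tau_a$ for the positive Dehn twist about a curve $a$. For the standard facts about open books used below, see \cite{Et}.

\step{1}{The open book} Every contact manifold is obtained from the standard $S^3$ by Legendrian surgeries and a single contact $(+1)$-surgery \cite[Corollary 1.4 and its proof]{DGS}. So there is a Legendrian knot $a\subset M$ such that Legendrian surgery on $a$ gives a contact manifold $(M_1,\xi_1)$ obtained from $S^3$ by Legendrian surgeries.

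Put $a$ on a page of a supporting open book $(S_0,h_0)$, as a homologically nontrivial curve. Then $(S_0,h_0\tau_a)$ supports $\xi_1$. Stabilize positively along an arc which crosses $a$ once. We obtain an open book $(S,h)$ for $\xi$ with $h=\tau_bh_0$, where $b$ is the core of the Hopf band and meets $a$ once. The open book $(S,h\tau_a)$ still supports $\xi_1$.

Let $\Sigma\subset S$ be a neighborhood of $a\cup b$ and let $J=\partial\Sigma$. The surface $\Sigma$ is an annulus along $a$ with a positive Hopf band plumbed on, so $J$ is a negative double in $-M$. By the chain relation,
$$h\tau_J=h(\tau_a\tau_b)^6.$$
This monodromy is obtained from $h\tau_a$ by adding eleven positive twists about nonseparating curves, and each of these is a Legendrian surgery. Hence the contact manifold supported by $(S,h\tau_J)$ is obtained from $S^3$ by Legendrian surgeries.

It remains to see that adding $\tau_J$ is a single Legendrian surgery. This needs an argument, because $J$ bounds in $S$ and so cannot be made Legendrian on the page.

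\step{2}{Twisting along a Liouville surface} We recall the local form of the relation between Dehn twists and surgery; see \cite[Section 5]{Et} and \cite{Av}. Let $(S',\lambda')$ be a Liouville domain of dimension two. Suppose $S'\times[-\ell,\ell]$, with the contact form $dz+\lambda'$, is embedded in $(M,\xi)$. Let $\tau_J$ be supported in an annulus $\nu(J)\subset S'$. To \emph{twist along $S'$} is to replace the contact form by
$$dz+(1-\chi(z))\lambda'+\chi(z)\tau_J^*\lambda',$$
where $\chi$ increases slowly from $0$ to $1$, and to reglue $S'\times\{\ell\}$ by $\tau_J$. This is possible once $\ell$ exceeds a bound which depends only on $\tau_J$ and $\lambda'|_{\nu(J)}$. Nothing changes outside $\nu(J)\times[-\ell,\ell]$.

Twisting along a page adds $\tau_J$ to the monodromy. For any $S'$, the boundary of $S'\times[-\ell,\ell]$ is convex after rounding corners, so deforming $\lambda'$, $\ell$ and $\tau_J$ changes the result only by an isotopy. If every component of $S'-J$ meets $\partial S'$, then $\lambda'$ can be deformed until $J$ is Legendrian, with contact framing given by $S'$. In that case twisting is Legendrian surgery on this knot.

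\step{3}{Changing the surface} Since $a$ is nonseparating, $S$ has a Liouville form $\lambda$ which equals $y\,d\vartheta$ on a neighborhood $\{|y|<3\varepsilon\}$ of $a=\{y=0\}$, disjoint from $\nu(J)$. Take $\ell$ large enough for twisting by $\tau_J$. In the Thurston-Winkelnkemper construction of $\xi$ we may arrange that $(M,\xi)$ contains $(S\times[-3\ell,3\ell],\,dz+\lambda)$.

Cut $S$ along $a$ and extend each of the two sides across $a$ by a collar of width $\varepsilon$. We obtain a surface $S'$ and an immersion $\iota:S'\to S$ which is two-to-one over $\{|y|\leq\varepsilon\}$ and injective elsewhere. The Liouville field $y\partial_y$ points out of the two new boundary circles. Choose $f:S'\to[-2\ell,2\ell]$ which equals $2\ell$ and $-2\ell$ on the two sheets over $\{|y|\leq\varepsilon\}$ and vanishes outside $\{|y|<2\varepsilon\}$. Then
$$S'\times[-\ell,\ell]\to S\times[-3\ell,3\ell],\qquad(x,z)\mapsto(\iota(x),z+f(x))$$
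is an embedding. It pulls the contact form back to $dz+\lambda'$, where $\lambda'=\iota^*\lambda+df$ makes $S'$ a Liouville domain.

The embedding is the identity on $\nu(J)\times[-\ell,\ell]$, so twisting along $S$ and twisting along $S'$ are the same operation. Both components of $S'-J$ meet $\partial S'$. By Step 2, adding $\tau_J$ is therefore Legendrian surgery on a knot $L$ isotopic to $J$. The contact framing of $L$ is the framing given by $\Sigma$, so $tb(L)=0$. The isotopy takes the tangent field of $J$, viewed as a section of $\xi|_\Sigma\simeq T\Sigma$, to the tangent field of $L$. Hence $rot(L)=\pm\chi(\Sigma)=\pm1$. \qed

\section{The plus version}\label{sec:plus}

In this section we construct the map $\Phi^+$ of Theorem~\ref{thm:main}. Fix $M$ and $\fs$, and put $Y=-M$.

\subsection{Finitely many contact structures}

\begin{prop}\label{prop:finite}
Let $\xi_1,\dots,\xi_r$ be contact structures on $M$ with Spin$^c$-structure $\fs$. There is a homogeneous $\A(M)$-linear isomorphism $\Phi:F^H(Y,\fs)\to F^{SW}(Y,\fs)$ such that $\Phi(c^H(\xi_i))=\pm c^{SW}(\xi_i)$ for all $i$.
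\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:lift} to each $\xi_i$. We obtain negative doubles $L_i$ in solid tori $V_i\subset Y$, which we may assume disjoint after isotoping the $\xi_i$, and contact structures $\widetilde\xi_i$. Let $\widetilde Y_i=Y_1(L_i)$, and let $\widetilde Y$ be the result of $(+1)$-surgery on all the $L_i$. Let $v_i=\pi^1_0(L_i^*)$ be as in \eqref{eq:v}, with right inverse $s_i$.

Choose an open book for $\widetilde\xi_i$ with connected binding $K_i\subset\widetilde Y_i$ and genus $g_i\geq1$. Isotope $K_i$ off the $V_l$, $l\neq i$. The knot $L_l$ and the circle $O$ used to define $s_l$ are null-homologous in $V_l$. So $K_i$ is also a null-homologous knot in $\widetilde Y$, and its handle maps commute up to sign with $v_l$ and $s_l$ for $l\neq i$. Fix $d$ so large that \eqref{eq:top} holds with $n=d$ for each $K_i\subset\widetilde Y_i$.

Apply Theorem~\ref{thm:compare} to $\widetilde Y$, with the knots $L_i^*$ and $j=0$, and with the knots $K_i$ and $j=g_i-1$. Let $\Psi:F^H(\widetilde Y)\to F^{SW}(\widetilde Y)$ be the resulting admissible isomorphism.

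\step{1}{Descent} By Lemma~\ref{lem:genusone}, Theorem~\ref{thm:compare} and \eqref{eq:factor},
$$\Psi(\ker v_i^H)\subset\Psi\big(N^H_0(L_i^*)\big)\subset\ker\pi^d_0(L_i^*)\subset\ker v_i^{SW}.$$
Let $T\subset\{1,\dots,r\}$. By Lemma~\ref{lem:sum}, $\Psi(\ker v^H_T)\subset\ker v^{SW}_T$. Since $v_T^H$ is surjective, there is a map $\Psi_T$ with
$$\Psi_T\circ v_T^H=v_T^{SW}\circ\Psi.$$
It has the right inverse $\pm v_T^H\circ\Psi^{-1}\circ s_T^{SW}$. By Theorem~\ref{thm:klt} and Lemma~\ref{lem:hopf} it is an isomorphism, and by (C1) it is admissible.

Let $\Phi$ be the map $\Psi_T$ for $T=\{1,\dots,r\}$; it is defined on $F^H(Y,\fs)$. Let $\Phi_i$ be the map $\Psi_T$ for $T=\{l: l\neq i\}$; it is defined on $F^H(\widetilde Y_i)$. Then
\begin{equation}\label{eq:square}
\Phi\circ v_i^H=\pm v_i^{SW}\circ\Phi_i.
\end{equation}

\step{2}{The lifted invariants} Fix $i$ and let $T=\{l:l\neq i\}$. By Lemma~\ref{lem:binding}, $c^{SW}(\widetilde\xi_i)$ lies in the subgroup $N^{SW}_{g_i-1}(K_i)$ of $F^{SW}(\widetilde Y_i)$. Hence $s_T(c^{SW}(\widetilde\xi_i))$ lies in the subgroup $N^{SW}_{g_i-1}(K_i)$ of $F^{SW}(\widetilde Y)$. By Theorem~\ref{thm:compare}, its image under $\Psi^{-1}$ is annihilated by $\pi^d_{g_i-1}(K_i)$. Applying $v_T^H$, we find that
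$$x_i=\Phi_i^{-1}\big(c^{SW}(\widetilde\xi_i)\big)$$
lies in the kernel of $\pi^d_{g_i-1}(K_i)$ on $HF^+(\widetilde Y_i)$.

This kernel is cyclic by \eqref{eq:top} and Theorem~\ref{thm:large}(2). By Lemma~\ref{lem:binding} it also contains $c^H(\widetilde\xi_i)$. Both $x_i$ and $c^H(\widetilde\xi_i)$ are primitive. So the kernel is infinite cyclic and each of them generates it. Thus
$$\Phi_i\big(c^H(\widetilde\xi_i)\big)=\pm c^{SW}(\widetilde\xi_i).$$
By \eqref{eq:v} and \eqref{eq:square}, $\Phi(c^H(\xi_i))=\pm c^{SW}(\xi_i)$.

\step{3}{Linearity} The classes which commute with $\Phi$ form a subgroup of $H_1(Y)$, and so do those which anticommute with it. The union of these two subgroups is $H_1(Y)$, so one of them is the whole group. If it is the second, we change the sign of $\Phi$ in every other degree. The result is $\A(M)$-linear, and it still matches the contact invariants up to sign because they are homogeneous.
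\end{proof}

\subsection{All contact structures}

Let $\Xi$ be the set of contact structures on $M$ with Spin$^c$-structure $\fs$. Fix the signs of $c^H(\xi)$ and $c^{SW}(\xi)$ arbitrarily for each $\xi\in\Xi$. For a finite set $\Xi_0\subset\Xi$, let $\mathcal E(\Xi_0)$ be the set of functions $\epsilon:\Xi\to\{\pm1\}$ for which some homogeneous $\A(M)$-linear isomorphism $\Phi$ satisfies
\begin{equation}\label{eq:signs}
\Phi(c^H(\xi))=\epsilon(\xi)\,c^{SW}(\xi)
\end{equation}
for all $\xi\in\Xi_0$. The sets $\mathcal E(\Xi_0)$ are closed in the compact space $\{\pm1\}^\Xi$. They decrease as $\Xi_0$ grows, and they are nonempty by Proposition~\ref{prop:finite}. Hence some $\epsilon$ belongs to all of them.

The pairs $(c^H(\xi),\epsilon(\xi)c^{SW}(\xi))$, $\xi\in\Xi$, lie in the finitely generated abelian group $\ker U\oplus\ker U$. The subgroup that they generate is therefore generated by the pairs with $\xi$ in some finite set $\Xi_0$. Let $\Phi^+$ be an isomorphism satisfying \eqref{eq:signs} on $\Xi_0$. Its graph contains the whole subgroup, so \eqref{eq:signs} holds for every $\xi\in\Xi$. This proves the plus version of Theorem~\ref{thm:main}. \qed

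\section{The hat version}\label{sec:hat}

In this section we deduce the hat version for $M$ from the plus version for a connected sum.

\subsection{Connected sum with a fibered manifold}

Let $(Z,\zeta)$ be the result of Legendrian surgery on a positive $(2,5)$-torus knot in $S^3$ with $tb=1$ and $rot=2$. Then $Z$ fibers over the circle with fiber of genus two, and $c_1(\fs_\zeta)$ takes the value $\pm2$ on the fiber. Hence $F(-Z,\fs_\zeta)\simeq\Z$, by \cite[Theorem 5.2]{OSs} and Theorem~\ref{thm:klt}. By Corollary~\ref{cor:primitive}, $c(\zeta)$ is a generator. We form connected sums at the base points, and we write $\fs^\#=\fs\#\fs_\zeta$.

\begin{lemma}\label{lem:hat}
There are homogeneous isomorphisms
\begin{align*}
\kappa^H&:\widehat{HF}(-M,\fs)\to HF^+(-(M\#Z),\fs^\#),\\
\kappa^{SW}&:\Hto(-(M\#Z),\fs^\#)\to\widetilde{HM}(-M,\fs)
\end{align*}
under which, for every $\xi$ with $\fs_\xi=\fs$, the contact invariants of $\xi$ and of $\xi\#\zeta$ correspond up to sign.
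\end{lemma}

\begin{proof}
By the K\"unneth formula \cite{OS1}, the plus complex of $-(M\#Z)$ is equivalent to $CF^-(-M)\otimes_{\Z[U]}CF^+(-Z)$. A cycle in $\widehat{CF}(-Z)$ representing the hat invariant $\widehat c(\zeta)$ spans a subcomplex $\Z[U]/U$ of $CF^+(-Z,\fs_\zeta)$, and the inclusion is a quasi-isomorphism. Hence $x\mapsto x\otimes\widehat c(\zeta)$ induces an isomorphism $\kappa^H$. It has the stated property because $\widehat c(\xi\#\zeta)=\pm\widehat c(\xi)\otimes\widehat c(\zeta)$ \cite{OSc}.

Let $C_M$ and $C_Z$ be monopole complexes for $(-M,\fs)$ and $(-Z,\fs_\zeta)$, and let $W$ be the $1$-handle cobordism between $M\sqcup Z$ and $M\#Z$. Since $c_1(\fs_\zeta)$ is not torsion, the connected sum theorem of \cite[Part V, Section 6]{KLT} applies. It states that $W$ induces a homotopy equivalence from the complex of $-(M\#Z)$ to the cone of $U\otimes1-1\otimes U$ on $C_M\otimes C_Z$. The first component of this map counts instantons of index $0$ on $W$. The second counts instantons of index $1$, with a constraint along an arc joining the ends $M$ and $Z$. As with other cobordism maps, the induced map on homology does not depend on the metric or the exact perturbation.

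The canonical cycle $\fc_\zeta$ is annihilated by $U$ and spans a subcomplex of $C_Z$ which carries its homology. So $x\mapsto x\otimes\fc_\zeta$ identifies $\widetilde{HM}(-M,\fs)$ with the homology of the cone. This defines $\kappa^{SW}$, without reference to $\xi$.

Given $\xi$, make $W$ into a Weinstein cobordism from $(M,\xi)\sqcup(Z,\zeta)$ to $(M\#Z,\xi\#\zeta)$, and compute with a large Taubes perturbation. Statement ($\ast$) also holds when an end is disconnected \cite[Remark 1.12]{HT}. It shows that the first component sends $\fc_{\xi\#\zeta}$ to $\pm\fc_\xi\otimes\fc_\zeta$. It also shows that the second component sends $\fc_{\xi\#\zeta}$ to a multiple of $\fc_\xi\otimes\fc_\zeta$, and this multiple is zero because the two components have degrees of opposite parity. Hence $\kappa^{SW}$ takes $c(\xi\#\zeta)$ to the class of $\pm\fc_\xi$ in $\widetilde{HM}(-M,\fs)$.
\end{proof}

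\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}

Let $\Phi^+_\#$ be the isomorphism of Section~\ref{sec:plus} for $(M\#Z,\fs^\#)$. By Lemma~\ref{lem:hat},
$$\widehat\Phi=\kappa^{SW}\circ\Phi^+_\#\circ\kappa^H$$
matches the hat invariants of every $\xi$ up to sign. This completes the proof of Theorem~\ref{thm:main}, and with \eqref{eq:taubes} the proof of Theorem~\ref{thm:ech}.

Part (1) of Corollary~\ref{cor:main} is immediate from the two theorems. For (2), all the groups are homologies of complexes of free abelian groups. A graded isomorphism between such homologies is induced by a chain homotopy equivalence. Tensoring this equivalence with $R$ gives an isomorphism over $R$ which commutes with change of coefficients. The contact invariants over $R$ are the images of the integral ones, so they correspond up to sign. \qed

\end{document}
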